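\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{rema}[prop]{Remark}

\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\s{\sigma}
\def\la{\lambda}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\pr{\operatorname{pr}}

\begin{document}

\title{A CAT(0) group that is not almost convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a group that acts properly and cocompactly on a
CAT(0) space and is not almost convex, in the sense of Cannon,
for any finite generating set. The proof relies on the stable
norms that a word metric induces on flats. Some of them are
forced to be Euclidean while another one cannot be, and
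refraction between the two kinds of flats produces geodesics
that meet from almost opposite directions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set~$S$. Following
Cannon~\cite{Can}, one calls $(G, S)$ {\it almost convex} if
there exists a constant~$N$ such that any two points of a ball
of the Cayley graph that lie at distance at most~$2$ can be
connected inside that ball by a path of length at most~$N$. In a
free group with a free basis, balls are convex. In~$\ZZ^2$ with
its usual basis they are not, but it is enough to go around a
unit square on the correct side.

Many groups of nonpositive curvature behave in the same way, at
least for a suitable generating set. This is so for cocompact
groups of hyperbolic isometries~\cite{Can}, for Coxeter
groups~\cite{DaS}, for the groups of closed geometric
$3$-manifolds not modelled on Sol~\cite{ShS}, and for Wise's
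non-Hopfian group~\cite{Eld}. On the other hand, the classical
finitely presented groups for which no generating set works, the
lattices of Sol~\cite{CFGT} and the groups $BS(1, n)$ with
$n \ge 2$~\cite{MiS}, have exponential Dehn function. Recall
that a {\it CAT(0) group} is one that acts properly and
cocompactly by isometries on a CAT(0) space. As all balls in
such a space are convex, one is led to ask:

\begin{ques}\label{Q:main}
Is every CAT(0) group almost convex for some finite generating
set?
\end{ques}

As far as we know, the question has remained open. We show that
the answer is negative.

\begin{prop}\label{P:main}
There exists a CAT(0) group~$G$ such that $(G, S)$ is not almost
convex for any finite generating set~$S$.
\end{prop}

The difficulty lies in the words ``for any''. Almost convexity
depends on the generating set~\cite{Thi}, and it may fail in a
CAT(0) group for a particular one: the closest earlier result is
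due to Elvey Price~\cite{Elv}, who found such a set
for~$F_2 \times F_2$. Here the set~$S$ is unknown, and it may be
so large that the word metric is, after rescaling and at large
distances, within a factor $1 + \e$ of a CAT(0) metric. So we
must find a defect that every word metric has, and then amplify
it.

The defect comes from the groups of Leary and
Minasyan~\cite{LeM}, in which a free abelian subgroup is
commensurated by rotations of infinite order. We attach such
groups to some of the flats of a product of two trees and a line
(Section~\ref{S:group}). Every word metric is then
asymptotically Euclidean on these flats, whereas it cannot be on
a certain neighbouring flat (Sections~\ref{S:lower}
and~\ref{S:round}). Geodesics that cross the latter flat are
refracted like rays of light. Those that pass on the two sides
of one of its corners meet again at a positive angle, and, by
sending them repeatedly through rotated copies of the flat, we
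bring that angle as close to a straight angle as we wish
(Section~\ref{S:ridges}). This is incompatible with almost
convexity (Section~\ref{S:ball}).

\section{The group and its flats}\label{S:group}

We write $\vert v\vert$ and $v \cdot v'$ for the Euclidean norm
and scalar product, and $(e_1, e_2, e_3)$ for the standard basis
of~$\RR^3$. Let $\rho_1, \rho_2$ be the rotations of angle
$\arccos(3/5)$ about~$e_1$ and~$e_3$. That angle is an
irrational multiple of~$\pi$, so the group~$\Gamma$ they
generate is dense in~$SO(3)$. We put
$$L = \langle \ZZ^3, t_1, t_2 \,;\, t_i v t_i^{-1} = \rho_i(v)
\mbox{ for $v \in 5\ZZ^3$ and $i = 1, 2$} \rangle.$$
This is the construction of~\cite{LeM}, with two stable letters
instead of one. Next, let
$$H_0 = F(a, a') \times F(b, b') \times \langle z \rangle$$
be the product of two free groups of rank~$2$ and an infinite
cyclic group. Let $\Sigma$ be the finite group of automorphisms
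of~$H_0$ generated by the one that inverts $a$ and~$a'$, the one
that inverts~$z$, and the {\it swap}, which exchanges $a$
with~$b$ and $a'$ with~$b'$; generators that are not mentioned
are fixed. We put $H = H_0 \rtimes \Sigma$, and we consider the
subgroups
$$E = \langle a, b', z\rangle, \quad
E' = \langle a', b', z\rangle, \quad
P = \langle a, z\rangle, \quad
Q = \langle ab, z\rangle, \quad
B = \langle a, b, z\rangle.$$
The homomorphism that maps $a, a'$ to~$e_1$, $b, b'$ to~$e_2$,
and $z$ to~$e_3$ embeds each of them in~$\ZZ^3$. We use it to
give them coordinates.

\begin{defi}
We denote by~$G$ the group obtained by amalgamating $H$ with
four copies of~$L$, along $E$, $E'$, $P$, and~$Q$ respectively,
by means of the above embeddings. Nothing is attached along~$B$.
\end{defi}

\begin{lemm}
The group~$G$ is a CAT(0) group.
\end{lemm}

\begin{proof}
The group~$H$ acts properly and cocompactly on
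$T \times T \times \RR$, where $T$ is the Cayley tree of a free
group of rank~$2$. The group~$L$ acts on~$\RR^3$, by
translations for~$\ZZ^3$ and by~$\rho_i$ for~$t_i$, and it acts
on its Bass--Serre tree~$T_L$, which is locally finite. Each
vertex stabilizer acts properly and cocompactly on~$\RR^3$, so,
as in~\cite{LeM}, $L$ acts properly and cocompactly
on~$\RR^3 \times T_L$. Each of $E, E', P, Q$ acts properly and
cocompactly on its linear span in~$\RR^3$, and that span embeds
isometrically and equivariantly in both spaces. By the
equivariant gluing theorem \cite[II.11.18]{BrH}, an amalgam of
this kind acts properly and cocompactly on a CAT(0) space in
which the two given spaces embed isometrically and
equivariantly. We apply the theorem four times.
\end{proof}

Until the end of Section~\ref{S:ball}, we fix an arbitrary
finite generating set~$S$ of~$G$, with word metric~$d$. The
stable length $\Vert g\Vert = \lim d(1, g^k)/k$ is invariant
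under conjugation. On a free abelian subgroup~$\ZZ^m$ of~$G$, it
extends to a seminorm on~$\RR^m$, which is a norm because
abelian subgroups of CAT(0) groups are undistorted, by the flat
torus theorem~\cite[II.7.1]{BrH}. This is the {\it stable norm}
(compare~\cite{Bur}), and, by subadditivity, the elements~$g$ of
the subgroup satisfy
\begin{equation}\label{E:stable}
\Vert g\Vert \le d(1, g) \le \Vert g\Vert + o(\Vert g\Vert).
\end{equation}
We rescale the edges of the Cayley graph so that $\Vert z\Vert$
is~$1$. In each copy of~$L$, the stable norm of~$\ZZ^3$ is
$\Gamma$-invariant, hence equal to the Euclidean norm. So {\it
the stable norm is the Euclidean norm on $E, E', P, Q$, and on
their images under~$\Sigma$}.

We know less about~$B$. Let $N$ be its stable norm, and let
$$\Omega = \{\la \in \RR^3 \,;\, \la \cdot v \le N(v)
\mbox{ for every~$v$}\}$$
be the dual unit ball. We write its points as $(p, q, s)$, and
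$r$ then stands for $\sqrt{1 - s^2}$. Owing to~$\Sigma$, the set
$\Omega$ is invariant under changing signs of coordinates and
under exchanging~$p$ and~$q$. As $N$ is Euclidean on the planes
spanned by $P$, $\langle b, z\rangle$, and~$Q$, the Hahn--Banach
theorem shows that the orthogonal projection of~$\Omega$ on each
of them is the unit disk. By symmetry and convexity, $\Omega$
contains these three disks. For $(p, s)$ in the open unit disk,
we put
$$n(p, s) = \max\{q \,;\, (p, q, s) \in \Omega\}.$$
We denote by~$V$ the open part of the unit sphere defined by
$p > r/2$ and $q > r/2$, and by~$\Delta$ the open half-circle
defined in~$V$ by $p = q$.

\begin{lemm}\label{L:n}
The function~$n$ is positive and continuous, and $\Delta$ is
contained in~$\partial\Omega$. For $\la = (p, q, s)$ in~$V$, we
have $n(p, s) < r$, and $n(p, s) - q$ is positive, zero, or
negative according as $\la$ is interior to~$\Omega$,
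on~$\partial\Omega$, or outside~$\Omega$. In particular,
$n(p, s) - q$ and $n(q, s) - p$ have the same sign.
\end{lemm}

\begin{proof}
The function~$n$ is concave, hence continuous, and it is
positive since $\Omega$ contains $(\pm r, 0, s)$ and
$(0, r, s)$. Projecting on the plane of~$Q$ gives
$p + n(p, s) \le r\sqrt2$. This implies $n(p, s) < r$ for
$p > r/2$, and, as $\Omega$ contains~$\Delta$, it implies
$\Delta \subseteq \partial\Omega$. The rest follows from the
fibre of~$\Omega$ over~$(p, s)$ being $[-n(p, s), n(p, s)]$, and
from the symmetry in $p$ and~$q$.
\end{proof}

\begin{rema}\label{R:ray}
Consider either $N$ or the Euclidean norm, and let
$\la = (p, q, s)$ lie on the boundary of the dual unit ball.
There exists a vector~$u$ of norm~$1$ satisfying
$\la \cdot u = 1$; we call it a {\it ray} of~$\la$. By
invariance under sign changes, $q > 0$ implies $u_2 \ge 0$. If,
in addition, $p^2 + s^2 < 1$ holds, then we have $u_2 > 0$,
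since the norm is Euclidean on the plane $v_2 = 0$. The same
statements hold with the first two coordinates exchanged.
\end{rema}

The edges of the Bass--Serre tree of the amalgam~$G$ are the
left cosets of $E, E', P$, and~$Q$. We call these cosets {\it
doors}. Removing an edge splits the tree into two components,
hence splits~$G$ into two parts according to the position of the
vertex~$gH$. We call them the {\it $H$-side} and the {\it
$L$-side} of the door, after the type of the end of the edge
that lies in the component. Only finitely many edges separate
$H$ from a vertex~$gH$ with $g \in S^{\pm1}$, so there exists a
constant~$C_0$ such that
\begin{equation}\label{E:door}
\parbox{0.8\textwidth}{two adjacent vertices of the Cayley graph
that lie on different sides of a door are both within
distance~$C_0$ of that door.}
\end{equation}

\section{Lower bounds in a product of trees}\label{S:lower}

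A geodesic of~$G$ between two points of~$H_0$ may leave~$H_0$,
and it may make detours in the two trees. We show here that,
along the flats we are interested in, nothing is gained in this
way to first order.

Let us call {\it sheet} a left coset in~$H_0$ of one of the
images of $E, E', P, Q$ under~$\Sigma$. Every door contained
in~$H$ is at uniformly bounded distance from a sheet. A {\it
chain} is a finite sequence $h_0, \dots, h_m$ in~$H_0$; its {\it
steps} are the pairs $(h_i, h_{i+1})$, and its length is
$\sum d(h_i, h_{i+1})$.

\begin{lemm}\label{L:chain}
There exists a constant~$C$ with the following property. Assume
that $\gamma$ is a path of length~$\ell$ in the Cayley graph,
with ends in~$H_0$, and that $K \ge 1$ holds. Then the ends
of~$\gamma$ are connected by a chain with $m \le 2\ell/K + 1$
steps and length at most $\ell + Cm$, each step of which either
has length at most $K + C$ or lies in a sheet. Each~$h_i$ is
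within distance~$C$ of a marked vertex of~$\gamma$, and a
subpath of length~$\ell'$ carries at most $2\ell'/K + 3$ marks.
\end{lemm}

\begin{proof}
Say that a vertex is {\it low} if it is within distance~$C_0$
of~$H$. Let $u, u'$ be successive low vertices of~$\gamma$ that
are not adjacent on~$\gamma$. By~\eqref{E:door}, the vertices
between them all lie on the $L$-side of one door contained
in~$H$. The first and the last of these vertices are connected
to~$H$ by paths of bounded length, which must change sides.
Hence $u$ and~$u'$ are at bounded distance from that door, and
therefore from one sheet.

Let $u_0$ be the origin of~$\gamma$. Given~$u_j$, let $u'_j$ be
the last low vertex that comes at most~$K$ after~$u_j$
along~$\gamma$, and, unless $u'_j$ is the end of~$\gamma$, let
$u_{j+1}$ be the next low vertex. Then $u_{j+1}$ comes more
than~$K$ after~$u_j$. We mark $u_0, u'_0, u_1, u'_1, \dots$, and
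we replace each mark but the first and the last with a nearby
point of~$H_0$, choosing the points for $u'_j$ and~$u_{j+1}$ in
one sheet when these vertices are not adjacent.
\end{proof}

\begin{lemm}\label{L:fine}
For each $\e > 0$, there exists~$K$ such that any two points
$h, h'$ of~$H_0$ are connected by a chain of length at most
$(1 + \e) d(h, h') + K$, with at most $\e\, d(h, h') + K$ steps,
each of length at most~$K$.
\end{lemm}

\begin{proof}
Apply Lemma~\ref{L:chain} to a geodesic, with a large
parameter~$K_1$. Whenever a step lies in a sheet and has stable
length greater than~$K_1$, cut the corresponding straight
segment into equal parts of length between $K_1/2$ and~$K_1$,
and insert points of the sheet nearest to the division points.
By~\eqref{E:stable}, this multiplies the length of the step by
at most a factor that tends to~$1$ as $K_1$ goes to infinity.
\end{proof}

By a {\it line} in the Cayley tree of~$F(a, a')$, we mean the
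union of two of the four rays $a^{\pm\infty}$, $a'^{\pm\infty}$,
parametrized by~$\RR$ with the identity at~$0$; similarly
for~$F(b, b')$. Choose one line in each tree. The nearest point
projections on these lines and the exponent of~$z$ give a map
$$\pi = (\pi_1, \pi_2, \pi_3) : H_0 \to \ZZ^3.$$
We identify $\ZZ^3$ with the set of those elements of~$H_0$
whose first two components lie on the lines. The planes
$v_1 = 0$ and $v_2 = 0$ cut $\RR^3$ into four closed {\it
wedges}~$W_{\pm\pm}$, indexed by the signs of $v_1$ and~$v_2$.
The integer points of a wedge lie in a subgroup
$\langle x, y, z\rangle$ with $x \in \{a, a'\}$ and
$y \in \{b, b'\}$. So each wedge carries a stable norm, which
is~$N$ for $(x, y) = (a, b)$, and is Euclidean otherwise.

\begin{lemm}\label{L:proj}
For each $\e > 0$, there exists~$C_\e$ such that, for all
$h, h'$ in~$H_0$, the vector $v = \pi(h') - \pi(h)$ satisfies
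$$\max\bigl(\vert(v_1, 0, v_3)\vert,
\vert(0, v_2, v_3)\vert\bigr) \le (1 + \e)\, d(h, h') + C_\e.$$
\end{lemm}

\begin{proof}
An element~$\theta$ of~$\Sigma$ acts by conjugation in~$G$, so
it changes lengths by a bounded amount. For
$g = (g_1, g_2, z^k)$ and $\theta$ inverting~$z$, we have
$g\, \theta(g)^{-1} = z^{2k}$, whence
\begin{equation}\label{E:z}
d(1, g) \ge \vert k\vert - O(1).
\end{equation}
If $g_1$ is~$x^j$ with $x \in \{a, a'\}$, and $\theta$ inverts
$a, a'$, and~$z$, we have $g\, \theta(g)^{-1} = x^{2j} z^{2k}$,
whence
\begin{equation}\label{E:xz}
d(1, g) \ge \vert(j, 0, k)\vert - O(1).
\end{equation}

By symmetry, it is enough to bound $\vert(v_1, 0, v_3)\vert$.
For $v_1 = 0$, we use~\eqref{E:z}. Otherwise, take a chain as in
Lemma~\ref{L:fine}. Its first component moves in the tree by
bounded jumps, so it passes, in this order, at bounded distance
from the point~$\pi_1(h)$ of the line, from the point~$0$ if
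that point lies between $\pi_1(h)$ and~$\pi_1(h')$, and
from~$\pi_1(h')$. Cut the chain at these places. Between the
ends of the first piece, and between those of the last one,
$\pi_1$ changes by a bounded amount, and \eqref{E:z} applies. To
the one or two other pieces, \eqref{E:xz} applies up to a
bounded error. We conclude by the triangle inequality.
\end{proof}

\begin{prop}\label{P:calib}
Assume that $\Phi : \RR^3 \to \RR$ is $1$-Lipschitz on each
wedge for the norm of that wedge. Then, for each $\e > 0$, there
exists~$C'_\e$ such that all $h, h'$ in~$H_0$ satisfy
$$\Phi(\pi(h')) - \Phi(\pi(h)) \le (1 + \e)\, d(h, h') + C'_\e.$$
\end{prop}

\begin{proof}
Let $C_\e \ge 1$ be as in Lemma~\ref{L:proj}, and take the chain
that Lemma~\ref{L:fine} provides for~$\e/C_\e$. Each step moves
the two tree components by at most some constant~$K'$. Say that
$h_i$ is {\it close} to a wedge~$W$ if $\pi(h_i)$ lies in~$W$
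and both tree components of~$h_i$ are within distance~$K'$ of
the lines.

If $h_i$ is close to no wedge, then $\pi_1$ or~$\pi_2$ takes the
same value at $h_i$ and~$h_{i+1}$. On a plane where $v_1$
or~$v_2$ is constant, $\Phi$ is $1$-Lipschitz for the Euclidean
norm. So, by Lemma~\ref{L:proj}, $\Phi \circ \pi$ increases by
at most $(1 + \e) d(h_i, h_{i+1}) + C_\e$ along that step.

Now follow the chain. On meeting a point that is close to a
wedge~$W$, skip to the last point that is close to~$W$, and make
one more step if there is one. By~\eqref{E:stable},
$\Phi \circ \pi$ increases by at most the length of the skipped
part plus a constant. This happens at most four times. Hence the
total increase is at most $((1 + \e)^2 + \e)\, d(h, h')$ plus a
constant, which is enough as $\e$ is arbitrary.
\end{proof}

\section{A flat that is nowhere round}\label{S:round}

The stable norm of a word metric on~$\ZZ^3$ is polyhedral. We
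need a weak form of this classical fact for the subgroup~$B$
of~$G$.

\begin{prop}\label{P:round}
The boundary of~$\Omega$ contains no nonempty open subset of the
unit sphere.
\end{prop}

\begin{proof}
Assume that it does. In that open set, choose~$\la$ so that the
line~$\RR\la$ contains no nonzero integer point and lies in none
of the four planes $v_1 = 0$, $v_2 = 0$, $v_1 = \pm v_2$. The
only supporting plane of~$\Omega$ at~$\la$ is the tangent plane
to the sphere, so we have $N(\la) = 1$, and
\begin{equation}\label{E:strict}
\la \cdot v < N(v) \quad \mbox{for every nonzero~$v$
in~$\ZZ^3$}.
\end{equation}
Moreover, there exists $\theta < 1$ such that
$\la \cdot v \le \theta \vert v\vert$ holds on the four planes.
We take the axes of~$a$ and~$b$ as lines, so that $\pi$ is the
identity on~$B$.

We first claim that there exist $\theta' < 1$, $R$, and~$C_1$
with the following property: if a path of length~$\ell$ connects
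two points $h, h'$ of~$B$, and its vertices are at distance more
than~$R$ from~$B$, except in an initial and a final part of
length at most~$R$, then we have
\begin{equation}\label{E:far}
\la \cdot (h' - h) \le \theta' \ell + C_1.
\end{equation}
Choose $\e$ with $\theta(1 + \e) < 1$, and then $K$ so large that
$$\theta' = \theta(1 + \e)(1 + 2C/K) + 2C_\e/K$$
is less than~$1$. Consider the chain of Lemma~\ref{L:chain}.
Call a step {\it good} if the vector
$v = \pi(h_{i+1}) - \pi(h_i)$ lies in one of the four planes and
satisfies $\vert v\vert \le (1 + \e) d(h_i, h_{i+1}) + C_\e$. By
Lemma~\ref{L:proj}, a step with $v_1 = 0$ or $v_2 = 0$ is good.

Every step that lies in a sheet is good. Indeed, the image of a
sheet in each tree is a point or lies in a translate of the axis
of a generator, and two distinct such translates share at most
one vertex. So $\pi_1$ or~$\pi_2$ is constant on the sheet,
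unless the sheet is a coset in~$B$ of
$\langle ab^{\pm1}, z\rangle$, in which case we have
$v_1 = \pm v_2$ and $\vert v\vert = N(v) \le d(h_i, h_{i+1})$.
Next, if $R$ is large enough, every step of length at most
$K + C$ that starts at distance more than $R - C$ from~$B$ is
good, as one tree component is then too far from its line for
its projection to change. There remain boundedly many steps,
each of bounded length. Summing over the chain
gives~\eqref{E:far}.

Now let $g_k$ be a point of~$B$ nearest to~$k\la$, and let
$\gamma_k$ be a geodesic from~$1$ to~$g_k$. Its length is
$k + o(k)$, and $\la \cdot g_k$ is $k + O(1)$. Let $M_k$ be the
number of vertices of~$\gamma_k$ within distance~$R$ of~$B$.
Cutting $\gamma_k$ at these vertices, connecting them to~$B$,
and applying~\eqref{E:far}, we find
$k \le \theta' k + o(k) + O(M_k)$. So $M_k$ grows at least
linearly in~$k$.

The $R$-neighbourhood of~$B$ is a finite union of cosets~$Bf$.
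Hence $\gamma_k$ successively visits points
$h_1 f, \dots, h_m f$ of one such coset, with $m$ at least
linear in~$k$. The subpath from $h_i f$ to~$h_{i+1} f$
represents a conjugate of~$h_i^{-1} h_{i+1}$, so its length is
at least $N(h_{i+1} - h_i)$. At least half of these subpaths
have length bounded independently of~$k$. For them,
$h_{i+1} - h_i$ belongs to a fixed finite set of nonzero
vectors, and, by~\eqref{E:strict}, the length exceeds
$\la \cdot (h_{i+1} - h_i)$ by a fixed positive amount. The
initial and final subpaths have lengths at least
$\la \cdot h_1 - O(1)$ and $\la \cdot (g_k - h_m) - O(1)$. So,
for some $c > 0$, the length of~$\gamma_k$ is at least
$\la \cdot g_k + ck - O(1)$, a contradiction.
\end{proof}

\section{Ridges of distance functions}\label{S:ridges}

We now consider the distance from a remote point as a function
on the door~$P$. We identify $P$ with~$\ZZ^2$ by
$a^j z^l \mapsto (j, l)$, and we write $\pr(p, q, s) = (p, s)$.
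For $\s = (p, s)$ in the open unit disk, $\hat\s$ denotes the
point $(p, \sqrt{1 - p^2 - s^2}, s)$ of the unit sphere.

\begin{defi}
Let $\s_1, \s_2$ be distinct points of the open unit disk, and
let $\tau(w) = \min(\s_1 \cdot w, \s_2 \cdot w)$. We say that
$(\s_1, \s_2)$ is an {\it $H$-ridge} if, for each $\e > 0$,
there exist arbitrarily large numbers~$k$ for which one can find
a point~$o$ on the $H$-side of~$P$ and a number~$R$ satisfying
\begin{align}
d(o, w) &\ge R + \tau(w) - \e k
&&\mbox{for every~$w$ in~$P$,} \label{E:low}\\
d(o, w) &\le R + \tau(w) + \e k
&&\mbox{for every~$w$ in~$P$ with $\vert w\vert \le k$.}
\label{E:up}
\end{align}
An {\it $L$-ridge} is defined similarly, with $o$ on the
$L$-side. The {\it width} of a ridge is
$\vert\hat\s_1 - \hat\s_2\vert$.
\end{defi}

Thus a ridge records two families of geodesics from~$o$ that
reach the same place with the same length but in different
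directions. The width is less than~$2$, and it is close to~$2$
when the directions are almost opposite. We first construct one
ridge.

\begin{lemm}\label{L:first}
There exists an $H$-ridge.
\end{lemm}

\begin{proof}
By Proposition~\ref{P:round}, we can choose $\la = (p, q, s)$
in~$V$ and not on~$\partial\Omega$. By Lemma~\ref{L:n}, the
number $q' = n(p, s)$ satisfies $0 < q' < r$ and $q' \not= q$.
Let $q_1$ be the larger of~$q, q'$, and $q_2$ the smaller. We
shall prove that $((q_1, s), (q_2, s))$ is an $H$-ridge.

In the second tree, take the line with negative ray
$b'^{-\infty}$ and positive ray~$b^{+\infty}$. The line in the
first tree, and a number~$p'$, are chosen as follows:
$$\begin{array}{c|c|c|c}
& \mbox{negative, positive ray} & \mbox{wedge with norm~$N$}
& p' \\ \hline
q' < q & a^{-\infty},\ a'^{+\infty} & W_{-+}
& \sqrt{r^2 - q'^2} \\
q' > q & a'^{-\infty},\ a^{+\infty} & W_{++} & n(q, s)
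\end{array}$$
In both cases the other three wedges are Euclidean, and we have
$p' > p$, by Lemma~\ref{L:n} in the second case. Put
$$\la_0 = (p, q_2, s), \quad \la_1 = (p, q_1, s), \quad
\la_2 = (p', q_2, s),$$
and define $\Phi(v)$ to be $\la \cdot v$ on $W_{--}$
and~$W_{+-}$, $\la_0 \cdot v$ on~$W_{-+}$, and
$\min(\la_1 \cdot v, \la_2 \cdot v)$ on~$W_{++}$. As we have
$p < p'$ and $q_2 < q_1$, these formulas agree on the common
faces. Each vector used on a wedge lies on the boundary of the
dual unit ball for the norm of that wedge. So
Proposition~\ref{P:calib} applies to~$\Phi$.

Every point~$v$ of~$W_{++}$ is connected to~$W_{--}$ by a broken
line of length~$O(\vert v\vert)$, each segment of which lies in
one wedge, and along which $\Phi$ decreases at unit speed for
the norm of the current wedge. Indeed, choose $i \in \{1, 2\}$
with $\Phi(v) = \la_i \cdot v$, and move in the direction~$-u$,
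where $u$ is a ray of~$\la_i$. As $\la_{3-i} \cdot u \le 1$
holds, the minimum is still attained by~$\la_i$, and, by
Remark~\ref{R:ray}, we reach $W_{-+}$ or~$W_{+-}$. From there,
moving backwards along a ray of~$\la_0$ or of~$\la$
respectively, we reach~$W_{--}$.

Choose $v_0$ with $\la_1 \cdot v_0 = \la_2 \cdot v_0$ and such
that the unit ball centred at~$v_0$ lies in~$W_{++}$. Let
$\e > 0$ be given. Take a large number~$M$, then a much larger
number~$k$. Let $o$ and~$g_0$ be integer points nearest
to~$-kM\la$ and~$kv_0$, viewed as elements of~$H_0$, and put
$R = k(M + \Phi(v_0))$. For $w = (j, l)$, write
$g_w = g_0 b^j z^l$ and $\tau(w) = \min(q_1 j, q_2 j) + sl$.

For $v'$ in a bounded set, we have
$\vert v' + M\la\vert = M + \la \cdot v' + O(1/M)$. So the above
broken lines and~\eqref{E:stable} give
$d(o, g_w) \le R + \tau(w) + \e k$ for $\vert w\vert \le k$, if
$M$ and then $k$ are large enough.

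For the opposite inequality, note that $\pi(g_w)$ is
$\pi(g_0) + (0, j, l)$, with the second coordinate replaced
by~$0$ if it is negative. As $\tau$ increases with~$j$, we
obtain
$$\Phi(\pi(g_w)) - \Phi(\pi(o)) \ge R + \tau(w) - O(1).$$
For any fixed~$M'$, Proposition~\ref{P:calib} then gives
$d(o, g_w) \ge R + \tau(w) - \e k$ for $\vert w\vert \le M'k$
and $k$ large. If $M'$ is large enough, the same inequality
holds for $\vert w\vert \ge M'k$, because we have
$d(o, g_w) \ge \vert w\vert - O(k)$, whereas $\tau(w)$ is at
most $\vert(q_1, s)\vert\, \vert w\vert$ with
$\vert(q_1, s)\vert < 1$.

Finally, let $x$ be the swap, viewed as an element of~$H$. The
point~$g_0 x w$ is~$g_w x$, hence at bounded distance
from~$g_w$. So, up to a bounded error, the point
$(g_0 x)^{-1} o$, which lies in~$H$, satisfies~\eqref{E:low}
and~\eqref{E:up}.
\end{proof}

Next, a ridge can be carried across a flat to another door.

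\begin{lemm}\label{L:transfer}
$(i)$ If $(\s_1, \s_2)$ is an $H$-ridge and $\rho$ belongs
to~$\Gamma$, then $(\pr(\rho\hat\s_1), \pr(\rho\hat\s_2))$ is an
$L$-ridge.

$(ii)$ If $(\s_1, \s_2)$ is an $L$-ridge, with
$\s_i = (p_i, s_i)$, then $((n(\s_1), s_1), (n(\s_2), s_2))$ is
an $H$-ridge.

In both cases, it is assumed that the two new points are
distinct and lie in the open unit disk.
\end{lemm}

\begin{proof}
In case~$(i)$, let $A$ be the subgroup~$\ZZ^3$ of the copy
of~$L$ attached along~$P$, and put $\la_i = \hat\s_i$. In
case~$(ii)$, let $A$ be~$B$, and put
$\la_i = (p_i, n(\s_i), s_i)$. In both cases, $P$ is the plane
$v_2 = 0$ of~$A$, and $\la_i$ lies on the boundary of the dual
unit ball of the stable norm of~$A$. Let $\e, k, o, R$ be as in
the definition of a ridge, and let $g$ be a point of~$A$.

By~\eqref{E:door}, a geodesic from~$o$ to~$g$ passes within
distance~$C_0$ of some point~$w$ of~$P$. Using~\eqref{E:low} and
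$d(w, g) \ge \Vert g - w\Vert \ge \la_i \cdot (g - w)$, we obtain
\begin{equation}\label{E:flatlow}
d(o, g) \ge R + \min(\la_1 \cdot g, \la_2 \cdot g) - \e k - 2C_0.
\end{equation}
Assume that the second coordinate of~$g$ is nonnegative. By
Remark~\ref{R:ray}, we can write $g = w + tu$ with $u$ a ray
of~$\la_i$, $t \ge 0$, and $w$ in the plane spanned by~$P$.
There exists $c > 0$, depending only on $\la_1$ and~$\la_2$,
such that $\vert g\vert \le ck$ implies $\vert w\vert \le k/2$.
For such~$g$, \eqref{E:up} and~\eqref{E:stable} give
\begin{equation}\label{E:flatup}
d(o, g) \le R + \min(\la_1 \cdot g, \la_2 \cdot g) + \e k + o(k).
\end{equation}

As $\s_1$ and $\s_2$ are distinct, we can choose $v_0$ and
$c' > 0$ such that $\la_1 \cdot v_0 = \la_2 \cdot v_0$ holds and
the ball of centre~$v_0$ and radius~$2c'$ lies in the region
$v_2 > 0$, $\vert v\vert < c$. Let $g_0$ be a point of~$A$
nearest to~$kv_0$. In case~$(i)$, let $\xi$ be~$\rho^{-1}$, and
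let $x$ be a fixed product of letters~$t_i^{\pm1}$ that acts
on~$\RR^3$ as~$\xi$. In case~$(ii)$, let $\xi$ be the exchange
of the first two coordinates, and let $x$ be the swap. The
equality $x w x^{-1} = \xi(w)$ holds on a subgroup of finite
index in~$P$. So, for every~$w$ in~$P$, the element $g_0 x w$ is
at bounded distance from a point of~$A$ nearest to
$g_0 + \xi(w)$. Hence \eqref{E:flatlow} and~\eqref{E:flatup}
give the inequalities \eqref{E:low} and~\eqref{E:up} for the
pair $(\pr(\xi^{-1}\la_1), \pr(\xi^{-1}\la_2))$ and the point
$(g_0 x)^{-1} o$, with $R + k \la_1 \cdot v_0$, $c'k$, and
$2\e/c'$ in place of $R$, $k$, and~$\e$.

It remains to check the side. For large~$k$, the doors $P$ and
$g_0 x P$ are distinct edges of the Bass--Serre tree with a
common vertex, of type~$L$ in case~$(i)$ and of type~$H$ in
case~$(ii)$. The edge~$P$ separates $oH$ from that vertex. So
$o$ lies on the $L$-side of~$g_0 x P$ in case~$(i)$, and on its
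$H$-side in case~$(ii)$.
\end{proof}

Rotations do not change the distance between $\hat\s_1$
and~$\hat\s_2$, but crossing~$B$ does. By rotating a ridge
suitably before it crosses~$B$, we can make it wider.

\begin{prop}\label{P:wide}
There exist $H$-ridges of width arbitrarily close to~$2$.
\end{prop}

\begin{proof}
Let $\delta$ be the supremum of the widths of $H$-ridges. By
Lemma~\ref{L:first}, $\delta$ is positive. Assume $\delta < 2$.
Then $\Delta$ contains two points at distance~$\delta$. The
distance from the first one takes values on both sides
of~$\delta$ along~$\Delta$, so every point of~$V$ sufficiently
close to it is at distance~$\delta$ from some point of~$\Delta$.
Using Proposition~\ref{P:round}, we find $\la = (p, q, s)$ in
$V \setminus \partial\Omega$ and $\mu$ in~$\Delta$ with
$\vert\la - \mu\vert = \delta$. By Lemma~\ref{L:n}, the numbers
$q - p$ and $n(p, s) - q$ are nonzero. Exchanging $p$ and~$q$
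changes the sign of the first, but neither the sign of the
second nor the distance to~$\mu$. So we may assume that they
have the same sign.

Define $\Psi$ on~$V$ by
$$\Psi(p, q, s) = \bigl(\sqrt{r^2 - n(p, s)^2},\, n(p, s),\,
s\bigr).$$
This is a continuous map to the unit sphere, and it fixes every
point of~$\Delta$. The points $\la$ and~$\Psi(\la)$ lie on one
horizontal quarter-circle, and, by our choice of signs,
$\Psi(\la)$ is farther than~$\la$ from its midpoint. So the sum
of the first two coordinates is smaller for~$\Psi(\la)$ than
for~$\la$. We deduce $\Psi(\la) \cdot \mu < \la \cdot \mu$,
hence $\vert\Psi(\la) - \Psi(\mu)\vert > \delta$. By continuity,
we have $\vert\Psi(\la') - \Psi(\mu')\vert > \delta$ for all
pairs $(\la', \mu')$ in some neighbourhood of~$(\la, \mu)$
in~$V \times V$.

Take an $H$-ridge $(\s_1, \s_2)$ of width close to~$\delta$. As
$\Gamma$ is dense in~$SO(3)$, some element of~$\Gamma$ maps
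$(\hat\s_1, \hat\s_2)$ to a pair $(\la', \mu')$ in that
neighbourhood. Apply the two parts of Lemma~\ref{L:transfer} in
succession; by Lemma~\ref{L:n}, all points involved lie in the
open unit disk. We obtain an $H$-ridge $(\s'_1, \s'_2)$ for
which $\hat\s'_1$ and~$\hat\s'_2$ are $\Psi(\la')$
and~$\Psi(\mu')$ with the first two coordinates exchanged. Its
width is greater than~$\delta$, a contradiction.
\end{proof}

\begin{rema}
This is where we need flats of dimension~$3$. In the plane
$s = 0$, the directions of~$V$ fill less than a quarter-circle.
In space, two directions of~$V$ can be almost opposite, by being
close to the two poles.
\end{rema}

\section{Paths in a ball}\label{S:ball}

We can now prove Proposition~\ref{P:main}. On the two slopes of
a very wide ridge lie points that are much closer to~$o$ than
the crest is. We shall divide one side of a door into two
regions by comparing two Lipschitz functions, and use the fact
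that a path from one region to the other contains a vertex where
these functions almost agree. Crossing arguments of this type
are used against almost convexity in~\cite{CFGT, MiS}, with a
height function, and in the Cayley graph of the $3$-strand braid
group in~\cite{Deh}, with a pair of valuations.

Our estimates only hold up to errors that are small compared
with the scale, so we need a scale-invariant consequence of
almost convexity.

\begin{lemm}\label{L:linear}
Assume that $(G, S)$ is almost convex. Then there exists an
integer~$D$ such that any two points $x, y$ of a ball are
connected inside that ball by a path that stays within distance
$D\, d(x, y)$ of~$x$.
\end{lemm}

\begin{proof}
Here we give the edges length~$1$. By~\cite{Can}, there
exists~$N'$ such that two points of a ball at distance at
most~$3$ are connected inside that ball by a path of length at
most~$N'$. Let the given ball have integer radius~$R$. A
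geodesic from $x$ to~$y$ lies in the concentric ball of radius
$R + d(x, y)$. Given a path from $x$ to~$y$ in the ball of
radius $R' > R$, move each vertex that lies on the bounding
sphere one edge towards the centre, and reconnect successive
points inside the ball of radius $R' - 1$. The new path stays
within distance $N' + 1$ of the old one. After $d(x, y)$ rounds,
we obtain the result with $D = N' + 2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
Assume that $(G, S)$ is almost convex, let $D$ be as in
Lemma~\ref{L:linear}, and put $h = 2D + 2$. By
Proposition~\ref{P:wide}, there exists an $H$-ridge whose
width~$2\mu$ satisfies $\mu < 1$ and
\begin{equation}\label{E:mu}
h\sqrt{1 - \mu^2} - \mu < -1/2.
\end{equation}
By Lemma~\ref{L:transfer}$(i)$ and the density of~$\Gamma$, for
each $\eta > 0$ there exists an $L$-ridge $(\s_1, \s_2)$ with
$\s_1$ and~$\s_2$ within distance~$\eta$ of $(\mu, 0)$
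and~$(-\mu, 0)$ respectively. We take $\eta$ small in terms of
$D$ and~$\mu$, then $\e$ small, then $k$ large, with $o$ and~$R$
as in the definition of a ridge.

The subgroup~$E$ contains~$P$, and its stable norm is Euclidean.
So the proof of~\eqref{E:flatup} applies to~$E$, with
$\la_i = \hat\s_i$ and some constant~$c$. Let $K$ be the integer
part of $ck/(h + 1)$, and put
$$x = a^K b'^{hK}, \qquad y = a^{-K} b'^{hK}.$$
By \eqref{E:flatup} and~\eqref{E:mu}, both $x$ and~$y$ lie in
the ball of centre~$o$ and radius $R - K/3$. We have
$d(x, y) = 2K + o(K)$, so they are connected in that ball by a
path~$\gamma$ that stays within distance $(2D + 1)K$ of~$x$. On
the other hand, the distance from $x$ to~$P$ is at least~$hK$.
By~\eqref{E:door}, the whole path~$\gamma$ lies on the $H$-side
of~$P$.

For $g$ in~$G$ and $i = 1, 2$, define
$$\nu_i(g) = \min_{w \in P}\, \bigl(\s_i \cdot w + d(w, g)\bigr).$$
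The minimum exists since $\vert\s_i\vert$ is less than~$1$, and
$\nu_i$ is $1$-Lipschitz. For $g$ on the $H$-side of~$P$,
\eqref{E:door} and~\eqref{E:low} give
\begin{equation}\label{E:nu}
d(o, g) \ge R + \min(\nu_1(g), \nu_2(g)) - \e k - 2C_0.
\end{equation}
For $g = x$ and $g = y$, we have
$\nu_i(g) = \hat\s_i \cdot g + o(K)$ by~\eqref{E:stable}, whence
$\nu_1(x) > \nu_2(x)$ and $\nu_1(y) < \nu_2(y)$. Therefore
$\gamma$ contains a vertex~$g$ where
$\vert\nu_1(g) - \nu_2(g)\vert$ is at most twice the length of
an edge.

Let $w_1, w_2$ be points of~$P$ where the two minima are
attained for that vertex. We have $d(1, g) \le 3hK$, and
$$(1 - \vert\s_1\vert)\, \vert w_1\vert - d(1, g) \le \nu_1(g)
\le d(1, g),$$
so $\vert w_1\vert$ is at most $6hK/(1 - \mu - \eta)$. We deduce
\begin{align*}
\nu_1(g) + \nu_2(g)
&\ge \s_1 \cdot w_1 + \s_2 \cdot w_2 + \vert w_1 - w_2\vert\\
&\ge (\s_1 + \s_2) \cdot w_1
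\ge -\frac{12 h \eta}{1 - \mu - \eta}\, K \ge -K/5,
\end{align*}
the last inequality holding by the choice of~$\eta$. Then
\eqref{E:nu} gives $d(o, g) \ge R - K/10 - \e k - O(1)$, which
is greater than $R - K/3$. So $\gamma$ leaves the ball, a
contradiction. As $S$ was arbitrary, the proof is complete.
\end{proof}

\section{Further remarks}

Several classical properties of a generating set imply almost
convexity. This is the case for the falsification by fellow
traveller property of Neumann and Shapiro~\cite{NeS}
(see~\cite{Elv}). It is also the case for the existence of a
geodesic combing in which the paths to adjacent vertices fellow
travel, whether or not the corresponding language is regular:
one goes back along one geodesic by a bounded amount, crosses to
the other, and goes forward again. Proposition~\ref{P:main}
shows that no Cayley graph of~$G$ has either property.

The group~$G$ has torsion, and we use it: the symmetries
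in~$\Sigma$ are what gives control over detours in
Lemma~\ref{L:proj}. The argument also depends on the stable norm
of some flats being forced to be Euclidean. It therefore leaves
Question~\ref{Q:main} unanswered for torsion-free groups, and in
particular for the fundamental groups of closed Riemannian
manifolds of nonpositive curvature.

\end{document}
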